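# Regulators of curves in all weights and an Eisenstein–Kronecker formula for $L(E,n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every elliptic curve $E/\mathbb Q$ and every $n\ge2$, we express $L(E,n)$ through values of one explicit multiple Eisenstein–Kronecker series at algebraic points of $E$. For general $E$, such formulas were known for $n\le4$. More generally, we compute Beilinson's regulator on all of $K_{2n-2}$ of any curve by iterated integrals of logarithmic forms. The main step holds over any field: every rational motivic cohomology class of degree at least two is a Yoneda product of extensions of mixed Tate motives.

## 1. Introduction

Wendt [We] computed the homology of $\mathrm{GL}_3$ of an affine elliptic curve. His aim was an explicit description of the K-theory of the curve, modelled on the weight two complex of Goncharov and Levin. The main arithmetic purpose of such a description is to compute the regulator of a smooth projective curve $X$,
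$$\operatorname{reg}\colon K_{2n-2}^{(n)}(X)=H^2(X,\mathbb Q(n))\longrightarrow H^1(X(\mathbb C),\mathbb R(n-1)),$$
and hence special values of $L$-functions. We do this in every weight $n$.

### Previous results

The whole regulator of an arbitrary curve, and with it $L(E,n)$, had been computed in three weights.

- For $n=2$, by Bloch [Bl1] and Beilinson [Be2], refined by Goncharov and Levin [GL].
- For $n=3$, by Goncharov [Go1], who proved a conjecture of Deninger [De].
- For $n=4$, by Goncharov and Rudenko [GR].

Goncharov conjectured formulas for all $n$ in [Go1]. For $E$ without complex multiplication and $n\ge5$, I know of no proved expression for $L(E,n)$ by Eisenstein–Kronecker series on $E$. For number fields, Kupers, Rudenko and Sierra [KRS2] recently expressed all the values $\zeta_F(n)$ by multiple polylogarithms.

### New results

Let $\Lambda\subset\mathbb C$ be a lattice of covolume $y$. For $\lambda\in\Lambda$ put $\chi_\lambda(z)=\exp\big(\frac{\pi}{y}(z\bar\lambda-\bar z\lambda)\big)$. For $x_1,\dots,x_n\in\mathbb C/\Lambda$ define
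$$Z_n(x_1,\dots,x_n)=\sum_{\lambda_1+\dots+\lambda_n=0}\frac{\chi_{\lambda_1}(x_1)\cdots\chi_{\lambda_n}(x_n)}{\lambda_1\cdots\lambda_n\cdot\bar\lambda_1(\bar\lambda_1+\bar\lambda_2)\cdots(\bar\lambda_1+\dots+\bar\lambda_{n-1})},$$
omitting terms with zero denominator. The series converges absolutely (§5), and we extend it multilinearly to divisors. Up to sign, $Z_2$ is Bloch's series. The difference $Z_3(x_1,x_2,x_3)-Z_3(x_1,x_3,x_2)$ is the double series of Deninger and Goncharov.

**Theorem A.** *Let $E$ be an elliptic curve over $\mathbb Q$. Write $E(\mathbb C)=\mathbb C/(\mathbb Z+\mathbb Z\tau)$, with complex conjugation acting by $z\mapsto\bar z$, and let $y=\operatorname{Im}\tau>0$. For every $n\ge2$ there are finitely many $q_a\in\mathbb Q$ and $f_{a,j}\in\mathbb Q(E)^\times$ such that*
$$L(E,n)=y^{2\lfloor n/2\rfloor}\sum_a q_a\,Z_n(\operatorname{div}f_{a,1},\dots,\operatorname{div}f_{a,n}).$$
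*The tensor $\sum_a q_a f_{a,1}\otimes\dots\otimes f_{a,n}$ satisfies conditions (i) and (ii) below.*

Now take any compact connected Riemann surface with a smooth volume form. For a $(1,0)$-form $\varphi$, let $G\varphi$ be the function of mean zero for which $\varphi-\partial G\varphi$ is holomorphic. For nonzero meromorphic functions $f_j$ and a holomorphic $1$-form $\omega$, put
$$\theta(f_1)=d\log f_1,\qquad \theta(f_1,\dots,f_j)=G\big(\theta(f_1,\dots,f_{j-1})\big)\,d\log f_j,$$
$$I_\omega(f_1\otimes\dots\otimes f_n)=\int\theta(f_1,\dots,f_n)\wedge\bar\omega .$$
These integrals converge (§4.1). They are multilinear and depend only on the divisors of the $f_j$.

**Theorem B.** *Let $X$ be a smooth projective geometrically connected curve over a field $k\subset\mathbb C$. Put $F=k(X)$ and let $n\ge2$. For every $\xi\in H^2(X,\mathbb Q(n))$ there is a tensor $c\in(F^\times\otimes\mathbb Q)^{\otimes n}$ such that*
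$$\int_{X(\mathbb C)}\operatorname{reg}(\xi)\wedge\bar\omega=I_\omega(c)$$
*for every holomorphic $1$-form $\omega$. The same $c$ works for all embeddings $k\to\mathbb C$. Moreover:*

*(i) if $n\ge3$, applying the Steinberg symbol, with values in $K_2(F)_{\mathbb Q}$, to any two adjacent factors kills $c$;*

*(ii) applying any $I_\omega$ to a block of fewer than $n$ consecutive factors kills $c$.*

For the next result, a *mixed Tate motive* is a finite successive extension of motives $\mathbb Q(j)$ in Voevodsky's category, with larger twists as subobjects (§2). This definition requires no conjecture.

**Theorem C.** *Let $F$ be any field and let $n,\ell\ge2$. Every element of $H^\ell(F,\mathbb Q(n))$ is a composite*
$$\mathbb Q\to T_1[1]\to T_2[2]\to\dots\to T_{\ell-1}[\ell-1]\to\mathbb Q(n)[\ell],$$
*where the $T_j$ are mixed Tate motives over $F$ built from $\mathbb Q(1),\dots,\mathbb Q(n-1)$.*

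Beilinson conjectured that Ext groups of mixed Tate motives compute motivic cohomology (see [GR, §1.1]). Theorem C is the surjectivity half of this conjecture. If $F$ satisfies Beilinson–Soulé vanishing, so that the abelian category $MT(F)$ exists [Le], the theorem says that
$$\operatorname{Ext}^\ell_{MT(F)}(\mathbb Q,\mathbb Q(n))\to H^\ell(F,\mathbb Q(n))$$
is onto. For $\ell=2$ this map is always injective, so it is then bijective. Symbolic descriptions of these groups were known for $\ell=n$ [NS, To] and for $\ell=n-1$ ([Bo]; see also [KRS1] for $n=3$).

The last result is an analogue for curves, in the Hodge realization, of the universality of multiple polylogarithms.

**Theorem D.** *In the setting of Theorem B, let $0\to H^1(X(\mathbb C))\to\mathcal E_\xi\to\mathbb Q(-n)\to0$ be the extension of rational mixed Hodge structures defined by $\xi$. Suppose it does not split. Then there is a dense open $U\subset X$, defined over $k$, such that $\mathcal E_\xi$ is a subquotient of the ring of functions on the unipotent fundamental group of $U(\mathbb C)$, for any base point.*

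**What is not proved.** Goncharov's conjecture asks for a more special series, which comes from classical polylogarithms. That sharper form remains open for $n\ge5$. Theorem A stands to it as the formula of [KRS2] stands to Zagier's conjecture. I also do not address Wendt's proposed comparison of weight two complexes.

**Method and credits.** As in [We], the classes come from the homology of $\mathrm{GL}_N$, but here $N$ is arbitrary and no quotient of a building is computed. We realize each Chern class as a boundary map in the equivariant motive of a sphere bundle. We then give that motive a cell structure using all linear subspaces at once. The cell structure adapts Beilinson's basic lemma and Nori's cellular filtrations [No] to the arrangement motives of [BGSV]. The idea that higher products of units should give $L(E,n)$ is Deninger's [De]. Section 4 uses Hodge–Tate variations in the spirit of [BD]. Related series, indexed by trees, occur in Goncharov's theory of Hodge correlators [Go2].

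## 2. Tate motives and cell structures

Let $DM(F)$ be the stable $\infty$-category of Voevodsky motives over $F$ with rational coefficients. We use the following standard facts [CD].

**(M1)** The motive $M(Y)$ extends to a colimit-preserving functor on complexes of presheaves of $\mathbb Q$-vector spaces on finite type $F$-schemes. It satisfies homotopy invariance and h-descent. In particular it satisfies Zariski descent and Mayer–Vietoris for closed covers. We write $M(Y,Z)$ for the cone of $M(Z)\to M(Y)$.

**(M2)** For a smooth closed pair $Z\subset Y$ of codimension $c$, we have $M(Y,Y\setminus Z)\cong M(Z)(c)[2c]$, compatibly with transversal pullback. The powers of the hyperplane class $h$ give $M(\mathbb P^r)\cong\bigoplus_{j=0}^r\mathbb Q(j)[2j]$.

**(M3)** The objects $\mathbb Q(j)$ are compact. The group $H^\ell(F,\mathbb Q(n))=\operatorname{Hom}(\mathbb Q,\mathbb Q(n)[\ell])$ vanishes if $n<0$ or $\ell>n$. For $n=0$ it is $\mathbb Q$ in degree $0$ and zero otherwise.

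**(M4)** Vector bundles on smooth simplicial schemes have motivic Chern classes with the usual properties [Gi]. Let $\mathcal V$ be the tautological bundle on $B\mathrm{GL}_N(F)$, and let $m,n\ge1$. Every element of $H^{2n-m}(F,\mathbb Q(n))$ equals $\langle c_n(\mathcal V),z\rangle$ for some $N\ge n$ and some $z\in H_m(\mathrm{GL}_N(F),\mathbb Q)$. Indeed, the Chern character is a rational isomorphism [Bl2], and $c_n=(-1)^{n-1}(n-1)!\operatorname{ch}_n$ on $K_m(F)$.

Let $\mathcal T_{[a,b]}$ be the localizing subcategory generated by $\mathbb Q(a),\dots,\mathbb Q(b)$. By (M3), each of its objects has functorial triangles
$$M^{>j}\to M\to M^{\le j}\xrightarrow{\ \partial\ }M^{>j}[1],$$
with $M^{>j}$ built from twists $>j$ and $M^{\le j}$ from twists $\le j$ (compare [Le]). The piece of twist $j$ is $(\operatorname{gr}_jM)(j)$, where $\operatorname{gr}_jM$ is a complex of vector spaces. All these functors are exact and preserve colimits.

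We say that $M$ *lies in* a set of degrees if the homology of every $\operatorname{gr}_jM$ is concentrated in those homological degrees. Thus $\mathbb Q(j)[p]$ lies in degree $p$. A *mixed Tate motive* is an object of some $\mathcal T_{[a,b]}$ that lies in degree $0$ and has finite-dimensional graded pieces. It is compact.

**Lemma 2.1.** *If $T\in\mathcal T_{[a,b]}$ lies in degree $0$, then $T$ is a filtered colimit of mixed Tate motives in $\mathcal T_{[a,b]}$.*

*Proof.* Since mixed Tate motives are compact, the class of such colimits is closed under filtered colimits. We induct on $b-a$, the case $a=b$ being clear.

The object $T$ is the fibre of a map $W(a)\to T^{>a}[1]$, where $W$ is a vector space. Writing $W$ as a filtered union, we may assume it is finite-dimensional. By induction, $T^{>a}$ is a filtered colimit of mixed Tate motives $T_\nu\in\mathcal T_{[a+1,b]}$. The map factors through some $T_{\nu_0}[1]$. Then $T$ is the colimit, over $\nu\ge\nu_0$, of the fibres of $W(a)\to T_\nu[1]$. These fibres are mixed Tate. ∎

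A *cell structure* on $M\in\mathcal T_{[a,b]}$ is a sequence $0=M_{-1}\to M_0\to M_1\to\cdots$ in $\mathcal T_{[a,b]}$, with colimit $M$, such that $M_t/M_{t-1}$ lies in degree $t$. Then $M_t$ lies in degrees $\le t$, and $M/M_t$ lies in degrees $>t$.

**Lemma 2.2.** *Let $n,\ell\ge2$. Suppose $M$ has a cell structure and $M^{>r}$ lies in degrees $\ge p+\ell-1$. Then any class in $H^\ell(F,\mathbb Q(n))$ given by a composite*
$$\mathbb Q(r)[p]\xrightarrow{\ x\ }M^{\le r}\xrightarrow{\ \partial\ }M^{>r}[1]\xrightarrow{\ e\ }\mathbb Q(r+n)[p+\ell]$$
*factors as in Theorem C.*

*Proof.* By (M3), the map $x$ is an element of $H_p(\operatorname{gr}_rM)$. Since $M/M_p$ lies in degrees $>p$, it lifts to $M_p^{\le r}$. By naturality of $\partial$, the composite factors as
$$\mathbb Q(r)[p]\to M_p^{>r}[1]\to M_{p+1}^{>r}[1]\to\dots\to M_{p+\ell-2}^{>r}[1]\to\mathbb Q(r+n)[p+\ell].$$

Let $t\le p+\ell-2$. The object $M_t^{>r}$ lies in degrees $\le t$. In degrees $<t$, its graded pieces have the same homology as those of $M^{>r}$, which is zero. So $M_t^{>r}$ lies in degree $t$. Therefore
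$$T_j=M_{p+j-1}^{>r}(-r)[1-p-j]\qquad(1\le j\le\ell-1)$$
lies in degree $0$ and has positive twists. Twisting and shifting the chain above gives
$$\mathbb Q\to T_1[1]\to\dots\to T_{\ell-1}[\ell-1]\to\mathbb Q(n)[\ell].$$

We have $\operatorname{Hom}(\mathbb Q(a),\mathbb Q(n)[1])=0$ for $a\ge n$. Hence the last map factors through $T_{\ell-1}^{\le n-1}[\ell-1]$. By functoriality we may replace every $T_j$ by $T_j^{\le n-1}$.

By Lemma 2.1 and compactness, $\mathbb Q\to T_1[1]$ factors through $T_1'[1]$ for a mixed Tate motive $T_1'\in\mathcal T_{[1,n-1]}$. In the same way $T_1'\to T_2[1]$ factors through some $T_2'[1]$, and so on. ∎

## 3. Proof of Theorem C

The groups in question vanish if $F$ is finite (by Quillen's computation of its K-groups) or if $\ell>n$. So assume that $F$ is infinite and $\ell\le n$. All linear subspaces below are defined over $F$.

An *arrangement complement* in $\mathbb P^d$ is the complement of a finite nonempty set of hyperplanes. For $d=0$ it is a point.

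**Lemma 3.1.** *Let $U\subset\mathbb P^d$ be an arrangement complement and let $B$ be a finite union of hyperplanes. For a general hyperplane $H$, the motive $M(U,U\cap(B\cup H))$ belongs to $\mathcal T_{[0,d]}$ and lies in degree $d$.*

*Proof.* Here "general" means that $H$ contains no nonempty intersection of the given hyperplanes. This condition is inherited on restriction to any one of them. We induct on $d$. The case $d=0$ is trivial, so let $d\ge1$.

First let $B=\emptyset$, and induct on the number of removed hyperplanes. If there is one, the pair is $(\mathbb A^d,\mathbb A^{d-1})$ and its motive is zero. Otherwise write $U=U'\setminus A$, where $U'$ has one fewer hyperplane removed. By (M2) there is a triangle
$$M(U'\cap A,\,U'\cap A\cap H)(1)[1]\to M(U,U\cap H)\to M(U',U'\cap H).$$
By induction, both outer terms belong to $\mathcal T_{[0,d]}$ and lie in degree $d$. Hence so does the middle term.

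Next induct on the number of components of $B$. Write $B=B'\cup A$, where $A\not\subset B'$ is a hyperplane, and put $D=B'\cup H$. By (M1) there is a triangle
$$M(U\cap A,\,U\cap A\cap D)\to M(U,U\cap D)\to M(U,U\cap(B\cup H)).$$
The first term is zero or lies in degree $d-1$. The second lies in degree $d$. Hence the third lies in degree $d$. ∎

Let $U^{(q)}$ be the subpresheaf of $U$ that is the union of all $U\cap B$, where $B$ runs over finite unions of linear subspaces of dimension $\le q$. It is empty for $q<0$ and equals $U$ for $q\ge d$.

**Lemma 3.2.** *The motive $M(U^{(q)},U^{(q-1)})$ belongs to $\mathcal T_{[0,d]}$ and lies in degree $q$.*

*Proof.* We may assume $0\le q\le d$. The motive is the filtered colimit of the $M(U\cap B,U\cap D)$, where $D\subset B$ are finite unions of linear subspaces of dimensions $\le q-1$ and $\le q$ respectively.

Consider pairs of the following form. The set $B=\bigcup L_a$ is a union of distinct $q$-dimensional subspaces, and $D=\bigcup D_a$. Each $D_a$ is a union of hyperplanes of $L_a$ that contains $L_a\cap L_b$ for all $b\ne a$. One hyperplane of $D_a$ is general with respect to the others and to $U\cap L_a$.

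Such pairs are cofinal. For them, Mayer–Vietoris gives
$$M(U\cap B,U\cap D)=\bigoplus_aM(U\cap L_a,U\cap D_a).$$
Each $U\cap L_a$ is empty or an arrangement complement in $L_a$, so Lemma 3.1 applies. ∎

For a discrete group $\Gamma$ acting on a scheme $Y$, write $Y_{h\Gamma}$ for the simplicial scheme $\Gamma\backslash(E\Gamma\times Y)$.

**Proposition 3.3.** *Let $Y\subset\mathbb P^d$ be a union of arrangement complements. Let $\Gamma$ act linearly on $\mathbb P^d$, preserving $Y$. Then $M(Y_{h\Gamma})$ belongs to $\mathcal T_{[0,d]}$ and has a cell structure.*

*Proof.* Let $\mathfrak U$ be the set of all arrangement complements contained in $Y$. It is a $\Gamma$-stable open cover of $Y$, closed under finite intersections. Define a simplicial scheme by
$$\mathcal X_s=\Gamma\Big\backslash\coprod_{\substack{g_0,\dots,g_s\in\Gamma\\ U_0,\dots,U_s\in\mathfrak U}}U_0\cap\dots\cap U_s .$$
By Zariski descent and the Eilenberg–Zilber theorem, $M(\mathcal X_\bullet)=M(Y_{h\Gamma})$.

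The group acts freely on the index set, so $\mathcal X_s$ is a disjoint union of arrangement complements. On each component, the face maps are restrictions of linear automorphisms of $\mathbb P^d$. They therefore carry $\mathcal X_s^{(q)}$ into $\mathcal X_{s-1}^{(q)}$, where these skeleta are defined componentwise.

Let $M_t$ be the motive of the subcomplex of $\mathbb Q[\mathcal X_\bullet]$ whose term in degree $s$ is $\mathbb Q[\mathcal X_s^{(t-s)}]$. These subcomplexes exhaust $\mathbb Q[\mathcal X_\bullet]$. The differential maps the $t$-th subcomplex into the $(t-1)$-st. Hence
$$M_t/M_{t-1}=\bigoplus_{s=0}^tM\big(\mathcal X_s^{(t-s)},\mathcal X_s^{(t-s-1)}\big)[s].$$
By Lemma 3.2, this belongs to $\mathcal T_{[0,d]}$ and lies in degree $t$. ∎

*Proof of Theorem C.* Let $\xi\in H^\ell(F,\mathbb Q(n))$. By (M4), $\xi=\langle c_n(\mathcal V),z\rangle$ for some $z\in H_{2n-\ell}(\Gamma,\mathbb Q)$, where $\Gamma=\mathrm{GL}_N(F)$ and $N\ge n$. Put $r=N-n$ and
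$$Y=\{[v:w]\in\mathbb P(F^N\oplus F^{r+1}) : v\neq0,\ w\ne0\},$$
with $\Gamma$ acting on $v$. The arrangement complements $\{v_a\ne0,\ w_b\ne0\}$ cover $Y$. By Proposition 3.3, $M=M(Y_{h\Gamma})$ has a cell structure.

The projection $[v:w]\mapsto[w]$ identifies $Y_{h\Gamma}$ with the complement of the zero section in $\mathcal V\otimes\mathcal O(1)$ over $B\Gamma\times\mathbb P^r$. Form the triangle
$$M\to P\to C\to M[1],\qquad P=M(B\Gamma\times\mathbb P^r).$$
Here $P\in\mathcal T_{[0,r]}$. By (M2), the cone of $M(Y)\to M(\mathbb P^r)$ is $M(\mathbb P^r)(N)[2N]$. The object $C$ is its homotopy $\Gamma$-orbits, so it is built from sums of nonnegative shifts of this cone. Thus $C$ belongs to $\mathcal T_{[N,N+r]}$ and lies in degrees $\ge2N$.

Since $N>r$, it follows that
$$P=M^{\le r},\qquad C=M^{>r}[1].$$
In particular $M^{>r}$ lies in degrees $\ge2N-1$.

The top Chern class
$$c_N(\mathcal V\otimes\mathcal O(1))=\sum_jc_{N-j}(\mathcal V)\,h^j\colon\ P\to\mathbb Q(N)[2N]$$
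vanishes on $M$, because the bundle has a nowhere vanishing section on $Y_{h\Gamma}$. So it equals $e\circ\partial$ for some $e\colon M^{>r}[1]\to\mathbb Q(N)[2N]$.

Put $p=2n-\ell+2r=2N-\ell$. Let $x\colon\mathbb Q(r)[p]\to P$ be the product of $z$ with the inclusion of the top summand $\mathbb Q(r)[2r]$ of $M(\mathbb P^r)$. Composing with $x$ extracts the coefficient of $h^r$, so
$$e\circ\partial\circ x=\langle c_{N-r}(\mathcal V),z\rangle=\xi .$$
Since $p+\ell-1=2N-1$, Lemma 2.2 applies. ∎

## 4. Proof of Theorem B

### 4.1. The operator $G$

Let $\varphi$ be a $(1,0)$-form on $X(\mathbb C)$ that is $L^p$ for all $p<2$. The Hodge decomposition of currents gives $\varphi=\partial g+\eta$, where $\eta$ is holomorphic and $g$ is unique up to a constant. This defines $G\varphi$.

By elliptic regularity and the Sobolev embedding, $G\varphi$ is $L^q$ for all $q<\infty$. The form $d\log f$ is $L^p$ for all $p<2$. By Hölder's inequality, so is $G\varphi\cdot d\log f$. Thus $\theta$ and $I_\omega$ are well defined.

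Let $u$ be a smooth function on the complement of a finite set. We say that $u$ has *logarithmic growth* if it is $O(|\log|t||^m)$ near each puncture, for some $m$ and a local coordinate $t$. For such $u$, the boundary terms in Stokes' theorem on small circles around the punctures tend to zero. So if $\partial u=\varphi$ away from the punctures, with $\varphi$ as above, then the same equation holds for currents on $X(\mathbb C)$. Consequently
$$u=G\varphi+\text{constant},\qquad\int\varphi\wedge\bar\omega=0. \tag{1}$$

### 4.2. The tensor

By Theorem C, the restriction of $\xi$ to $F$ is a composite $\mathbb Q\to T[1]\to\mathbb Q(n)[2]$. The two maps define mixed Tate motives $A$ and $B$ with triangles
$$\mathbb Q(n)\to A\to T,\qquad T\to B\to\mathbb Q .$$
Put $V_0=V_n=\mathbb Q$, and $V_j=\operatorname{gr}_jT$ for $0<j<n$. The graded pieces of $B$ are $V_0,\dots,V_{n-1}$. Those of $A$ are $V_1,\dots,V_n$.

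The boundary maps between consecutive graded pieces are matrices
$$\phi_j\in\operatorname{Hom}(V_{j-1},V_j)\otimes H^1(F,\mathbb Q(1))=\operatorname{Hom}(V_{j-1},V_j)\otimes F^\times\qquad(1\le j\le n).$$
Choose bases of the $V_j$ and define
$$c_0=\sum_{a_1,\dots,a_{n-1}}(\phi_1)_{a_1}\otimes(\phi_2)_{a_2a_1}\otimes\dots\otimes(\phi_n)_{a_{n-1}}\in(F^\times\otimes\mathbb Q)^{\otimes n}.$$
We will show that $c=\pm\frac12c_0$ has the required properties. All signs $\pm$ below depend only on conventions, and not on the embedding of $k$.

If $n\ge3$, any three consecutive $V_j$ are graded pieces of $A$ or of $B$. Two consecutive boundary maps of a filtered object compose to zero. So $\phi_{j+1}\phi_j=0$ as a matrix with entries in $H^2(F,\mathbb Q(2))=K_2(F)_{\mathbb Q}$. This proves (i).

### 4.3. Hodge realization

By continuity of constructible motives [CD], the objects, their filtrations and the factorization of $\xi$ extend over a dense affine open $U\subset X$. Fix an embedding $k\to\mathbb C$. We use three standard facts.

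- There is a Hodge realization from constructible motives over $U$ to the derived category of mixed Hodge modules, compatible with the six operations [Tu]. It sends the class of a unit to its Kummer variation.
- Successive extensions of constant Tate objects in that category are admissible variations of mixed Hodge structure [Sa].
- The induced map from motivic cohomology to absolute Hodge cohomology is Beilinson's regulator [Be1, Hu].

We obtain an exact sequence of admissible variations
$$0\to\mathbb Q(n)\to\mathsf A\xrightarrow{\ \psi\ }\mathsf B\to\mathbb Q\to0$$
whose class is the realization of $\pm\xi|_U$. Let $K=[\mathsf A\to\mathsf B]$, placed in cohomological degrees $-1$ and $0$. From now on, cohomology of $U$ means that of $U(\mathbb C)$. Since $H^2(U)=0$, we get an extension of mixed Hodge structures
$$0\to H^1(U)(n)\to\mathbb H^0(U,K)\to\mathbb Q\to0. \tag{2}$$
Its class is the image of $\pm\xi|_U$ in absolute Hodge cohomology.

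Let $\epsilon\in\mathrm{Fil}^0\mathbb H^0(U,K)_{\mathbb C}$ lift $1$, where $\mathrm{Fil}$ is the Hodge filtration. The class of (2) is represented by the difference between $\epsilon$ and a rational lift of $1$. The real regulator is the $\mathbb R(n-1)$-component of this difference, in the decomposition $\mathbb C=\mathbb R(n)\oplus\mathbb R(n-1)$. Thus
$$\epsilon-\bar\epsilon=\pm2\operatorname{reg}(\xi)|_U. \tag{3}$$

Let $\mathsf V$ be $\mathsf A$ or $\mathsf B$. Its holomorphic bundle splits functorially as
$$\bigoplus_j\mathrm{Fil}^{-j}\cap W_{-2j}=\bigoplus_jV_j\otimes\mathcal O .$$
The weight filtration is flat, its graded pieces are constant, and Griffiths transversality holds. Hence the connection has the form
$$\nabla=d-\sum_j\Omega_j,\qquad\Omega_j\in\operatorname{Hom}(V_{j-1},V_j)\otimes\Omega^1(U).$$
The matrix $\Omega_j$ depends only on the Kummer subquotient with graded pieces $V_{j-1}$ and $V_j$. Therefore $\Omega_j=\pm d\log\phi_j$.

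**Lemma 4.1.** *Regard $v\in V_a\otimes\mathbb C$ as a holomorphic section of $\mathsf V$. Let $u=\bar v$ be its conjugate for the flat real structure, with components $u_j$ for $j\ge a$. Then:*

1. *$u_a$ is constant, and every vector of $V_a\otimes\mathbb C$ arises as $u_a$ for some $v$;*
2. *$\partial u_j=\Omega_ju_{j-1}$ for $j>a$;*
3. *every $u_j$ has logarithmic growth.*

*Proof.* Conjugation preserves $W$ and acts by a constant antilinear bijection on each graded piece. This gives the first claim. Since $v$ is holomorphic, $\nabla^{0,1}v=0$. So $\nabla^{1,0}u=0$, which is the second claim.

Near a puncture, flat sections are found by successively integrating forms with simple poles. Their components are therefore polynomials in $\log t$ with holomorphic coefficients. The matrix $\Pi$ of a real flat frame adapted to $W$ is block triangular with constant diagonal blocks, so the entries of $\Pi^{-1}$ have the same form. Conjugation is given by the single-valued matrix $\Pi\bar\Pi^{-1}$. This proves the third claim. ∎

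For $0\le a<b\le n$, define a $\operatorname{Hom}(V_a,V_b)$-valued form
$$\Theta_{b,a}=\Omega_b\,G\big(\Omega_{b-1}\,G(\cdots G(\Omega_{a+1})\cdots)\big).$$
Let $u$ be as in Lemma 4.1. By (1), $u_j=G(\Omega_ju_{j-1})+\kappa_j$ for $j>a$, with constant vectors $\kappa_j$. Put $\kappa_a=u_a$. Whenever the component $u_{b-1}$ is defined, repeated substitution gives
$$\Omega_bu_{b-1}=\sum_{j=a}^{b-1}\Theta_{b,j}\,\kappa_j. \tag{4}$$
The next lemma will remove the unknown constants $\kappa_j$ from the regulator.

**Lemma 4.2.** *If $(a,b)\ne(0,n)$, then $\int\Theta_{b,a}\wedge\bar\omega=0$.*

*Proof.* The spaces $V_a,\dots,V_b$ are all graded pieces of one of the variations $\mathsf A$, $\mathsf B$. Apply Lemma 4.1 to that variation. Then $\Omega_bu_{b-1}=\partial u_b$, so (1) and (4) give
$$\sum_{j=a}^{b-1}\Big(\int\Theta_{b,j}\wedge\bar\omega\Big)\kappa_j=0 .$$
By induction on $b-a$, the terms with $j>a$ vanish. Since $\kappa_a$ is arbitrary, the lemma follows. ∎

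Applying $I_\omega$ to the factors $a+1,\dots,b$ of $c_0$ replaces them by the matrix $\pm\int\Theta_{b,a}\wedge\bar\omega$. So Lemma 4.2 proves (ii).

### 4.4. The regulator

We compute $\mathbb H^0(U,K)_{\mathbb C}$ with smooth forms. A cocycle is a pair $(\alpha,\beta)$, where $\alpha$ is a $1$-form with values in $\mathsf A$ and $\beta$ is a section of $\mathsf B$, satisfying
$$\nabla\alpha=0,\qquad\psi\alpha=\nabla\beta .$$
The coboundaries are the pairs $(\nabla s,\psi s)$.

The class $\epsilon$ is represented by a cocycle in $\mathrm{Fil}^0$ of this complex. For such a cocycle, $\beta$ takes values in $V_0$, and $\alpha$ is a $(1,0)$-form with values in $V_1$. Since $\epsilon$ lifts $1$, we must have $\beta=1\in V_0$ and $\alpha=-\Omega_1$.

Write $\bar\beta=(1,u_1,\dots,u_{n-1})$ as in Lemma 4.1. The section $s=-(u_1,\dots,u_{n-1},0)$ of $\mathsf A$ satisfies $\psi s=\beta-\bar\beta$. So $\epsilon-\bar\epsilon$ is represented by the closed form
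$$\rho=\alpha-\bar\alpha-\nabla s,$$
which takes values in $\ker\psi=V_n\otimes\mathbb C=\mathbb C$. Since $n\ge2$, the form $\alpha$ has no $V_n$-component. Taking $V_n$-components therefore gives
$$\rho=-\Omega_nu_{n-1}-(\bar\alpha)_n .$$
The last term has type $(0,1)$, so its product with $\bar\omega$ is zero.

By Lemma 4.1, the coefficients of $\rho$ are $O(|t|^{-1}|\log|t||^m)$ near the punctures. Let $\rho'$ be a smooth closed form on $X(\mathbb C)$ that represents $\operatorname{reg}(\xi)$. By (3), $\rho\mp2\rho'=dg$ for a smooth function $g$ on $U(\mathbb C)$. Integrating the bound on $\rho$ shows that $g$ has logarithmic growth. So $\int dg\wedge\bar\omega=0$ by (1).

Now use (4), with $a=0$ and $\kappa_0=1$, and then Lemma 4.2:
$$\pm2\int\operatorname{reg}(\xi)\wedge\bar\omega=\int\Omega_nu_{n-1}\wedge\bar\omega=\sum_{j=0}^{n-1}\Big(\int\Theta_{n,j}\wedge\bar\omega\Big)\kappa_j=\int\Theta_{n,0}\wedge\bar\omega .$$
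The last integral is $\pm I_\omega(c_0)$. The tensor $c_0$ was defined without reference to the embedding of $k$. This proves Theorem B. ∎

## 5. Proof of Theorem A

Give $\mathbb C/\Lambda$ its flat volume form.

**Proposition 5.1.** *For $n\ge2$, the series $Z_n$ converges absolutely, and*
$$I_{dz}(f_1\otimes\dots\otimes f_n)=2i(-1)^n\,\frac{y^n}{\pi^{n-1}}\,Z_n(\operatorname{div}f_1,\dots,\operatorname{div}f_n).$$

*Proof.* Put $w(\lambda)=|\lambda|^{-1}$ for $\lambda\neq0$, and $w(0)=0$. Then $w\in\ell^s(\Lambda)$ for all $s>2$. Define $w_1=w$ and $w_{j+1}=(w\cdot w_j)*w$, where $*$ is convolution.

Suppose $w_j\in\ell^s$ for all $s>2$. By Hölder's inequality, $w\cdot w_j\in\ell^t$ for all $t>1$. By Young's inequality, $w_{j+1}\in\ell^s$ for all $s>2$. So every $w_j$ takes finite values. The sum of the absolute values of the terms of $Z_n$ is $w_n(0)$, which proves convergence.

For the formula, expand in the characters $\chi_\lambda$. We have
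$$\partial_z\chi_\lambda=\frac\pi y\bar\lambda\,\chi_\lambda,\qquad\partial_{\bar z}\chi_\lambda=-\frac\pi y\lambda\,\chi_\lambda .$$
Hence $G(dz)=0$, and $G(\chi_\lambda\,dz)=\frac{y}{\pi\bar\lambda}\chi_\lambda$ for $\lambda\ne0$.

Let $\operatorname{div}f=\sum m_x(x)$. The function $f'/f=\partial_z\log|f|^2$ has mean zero, and $\partial_{\bar z}(f'/f)=\pi\sum m_x\delta_x$. So its Fourier coefficient at $\lambda\ne0$ is
$$-\lambda^{-1}\sum_xm_x\,\chi_\lambda(-x).$$

At each step in the definition of $\theta$, the Fourier coefficients of the product are given by convolution. This follows by taking Fejér means, since the convolution is dominated by a multiple of $w_j$. The constant coefficient of $\theta(f_1,\dots,f_n)/dz$ is therefore a sum over $\lambda_1+\dots+\lambda_n=0$. After the substitution $\lambda_j\mapsto-\lambda_j$, it equals
$$(-1)^{n-1}(y/\pi)^{n-1}Z_n(\operatorname{div}f_1,\dots,\operatorname{div}f_n).$$
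Multiplying by $\int dz\wedge d\bar z=-2iy$ gives the formula. ∎

We use Beilinson's theorem on modular curves ([Be2]; see also [DS, §5]), together with modularity [BCDT], in the following form.

> Let $E/\mathbb Q$ be an elliptic curve and let $n\ge2$. There is $\xi\in H^2(E,\mathbb Q(n))$ such that
> $$\operatorname{reg}(\xi)=L'(E,2-n)\,(2\pi i)^{n-1}\,\delta,$$
> where $\delta\in H^1(E(\mathbb C),\mathbb Q)$ is a nonzero class on which complex conjugation of $E(\mathbb C)$ acts by $(-1)^{n-1}$.

Write $\sim$ for equality up to a nonzero rational factor. The lattice $\Lambda=\mathbb Z+\mathbb Z\tau$ is stable under conjugation, so $\Lambda\otimes\mathbb Q=\mathbb Q+\mathbb Q\,iy$. There are two cases.

- If $n$ is odd, then $\delta\sim d\operatorname{Re}z$, and $\int\delta\wedge d\bar z\sim iy$.
- If $n$ is even, then $\delta\sim y^{-1}d\operatorname{Im}z$, and $\int\delta\wedge d\bar z\sim1$.

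In both cases,
$$\int\operatorname{reg}(\xi)\wedge d\bar z\ \sim\ i\,\pi^{n-1}\,y^{\,n-2\lfloor n/2\rfloor}\,L'(E,2-n).$$
Theorem B, applied with $k=\mathbb Q$, gives a tensor $c$ for which the left side is $I_{dz}(c)$. By Proposition 5.1,
$$\pi^{2n-2}L'(E,2-n)\sim y^{2\lfloor n/2\rfloor}Z_n(\operatorname{div}c),$$
where $\operatorname{div}$ is applied to each factor of $c$. Finally, the functional equation gives
$$L(E,n)=\pm\frac{(2\pi)^{2n-2}}{N_E^{\,n-1}(n-1)!\,(n-2)!}\,L'(E,2-n),$$
where $N_E$ is the conductor. Multiplying $c$ by a rational number preserves (i) and (ii), and yields Theorem A. ∎

## 6. Proof of Theorem D

Keep the notation of §4.3. Let $\pi=\pi_1(U(\mathbb C),x)$, with augmentation ideal $J$, and put $R=\varinjlim_m(\mathbb Q[\pi]/J^m)^*$. This is the ring of functions in the statement.

By Hain and Zucker [HZ], taking the fibre at $x$ identifies admissible unipotent variations with mixed Hodge structures $V$ equipped with an action $\mathbb Q[\pi]/J^m\to\operatorname{End}V$, for some $m$, that is a morphism of mixed Hodge structures. So the matrix coefficients of $\mathsf A$ and $\mathsf B$ span a mixed Hodge substructure $S\subset R$. It contains the constants and has only even weights.

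By the same theorem, the regular representation $R$ is the fibre of a union of variations $\mathsf R$. Consider the exact sequence
$$0\to\mathsf A\to\mathsf R\otimes\mathsf A\to(\mathsf R/\mathbb Q)\otimes\mathsf A\to0 .$$
The invariants in $(R/\mathbb Q)\otimes\mathsf A_x$ are exactly the crossed homomorphisms $\pi\to\mathsf A_x$. The connecting map from this space onto $H^1(U,\mathsf A)$ is a morphism of mixed Hodge structures. Its kernel consists of the principal crossed homomorphisms, whose coordinates lie in $S$. Using also the map $K\to\mathsf A[1]$, we obtain morphisms of mixed Hodge structures
$$\mathbb H^0(U,K)\to H^1(U,\mathsf A)\to(R/S)\otimes\mathsf A_x .$$

A class coming from $\mathbb H^0(U,K)$ becomes principal in $\mathsf B_x$. Its image is therefore killed by $1\otimes\psi$, so the composite lands in $(R/S)(n)$. On $H^1(U)(n)$, the composite is induced, up to sign, by the inclusion $H^1(U)=\operatorname{Hom}(\pi,\mathbb Q)\subset R$. It is injective on $H^1(X(\mathbb C))(n)$, because $H^1(X(\mathbb C))$ has weight $1$ and $S$ has even weights.

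The extension (2) is, up to sign, the pushout of $\mathcal E_\xi(n)$ along $H^1(X(\mathbb C))(n)\subset H^1(U)(n)$. So we obtain a morphism $\mathcal E_\xi\to R/S$ that is injective on $H^1(X(\mathbb C))$. A nonzero kernel would map isomorphically onto $\mathbb Q(-n)$ and split $\mathcal E_\xi$. Hence $\mathcal E_\xi$ embeds in $R/S$. ∎
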